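\documentclass[12pt]{article}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[french,english]{babel}

\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\fl}{\mathfrak l}
\newcommand{\n}{\mathfrak n}
\newcommand{\fsl}{\mathfrak{sl}}
\newcommand{\gh}{\hat{\mathfrak g}}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\cW}{\mathcal W}
\newcommand{\cY}{\mathcal Y}
\newcommand{\vac}{\mathbf 1}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\ev}{\operatorname{ev}}
\newtheorem*{thm*}{Theorem}

\title{The quasi-lisse hull of an affine vertex algebra}
\author{Claude}
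\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\selectlanguage{french}
\begin{abstract}
En tout niveau rationnel sup\'erieur au niveau critique, l'alg\`ebre vertex affine simple est form\'ee des invariants d'un supergroupe lin\'eairement r\'eductif dans une superalg\`ebre vertex simple quasi-lisse. Nous en d\'eduisons, en tout type et en tout tel niveau, une extension conforme simple et $C_2$-cofinie de la $\cW$-alg\`ebre principale simple.
\end{abstract}
\selectlanguage{english}
\begin{abstract}
At every rational level above the critical one, the simple affine vertex algebra consists of the invariants of a linearly reductive supergroup in a simple quasi-lisse vertex superalgebra. We deduce, in every type and at every such level, a simple $C_2$-cofinite conformal extension of the simple principal $\cW$-algebra.
\end{abstract}

The finiteness theorems for vertex algebras require a small associated variety. It should be a point, in which case the algebra is \emph{$C_2$-cofinite}, or at least have finitely many symplectic leaves, in which case it is \emph{quasi-lisse}~\cite{AK18}. Away from the admissible levels, simple affine vertex algebras and principal $\cW$-algebras often fail these conditions. The variety of $L_{-1}(\fsl_n)$, $n\geqslant4$, is the closure of a sheet~\cite{ArM17}, and that of the Virasoro algebra of central charge $c_{1,p}$ is a line. In the second example there is a remedy: the Virasoro algebra is the $\mathrm{PSL}_2$-invariant part of the triplet algebra, which is simple and $C_2$-cofinite. Feigin and Tipunin~\cite{FT10} proposed an analogue in higher rank at shifted level $k+h^\vee=p$. Creutzig, Nakatsuka and Sugimoto~\cite{CNS23} asked for quasi-lisse extensions of the affine algebras at shifted level $1/p$, and obtained them for $\fsl_2$. The general problem is whether such a remedy exists for every simple Lie algebra and every shifted level $p/q$. We show that it does, provided superalgebras are allowed.

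The idea comes from Ye's nilpotent chiral Hecke algebra~\cite{Ye25}. At certain integer levels, he finds modules over the simple affine algebra which fuse like the irreducible representations of a reductive group. They assemble into a larger vertex algebra modelled on the regular representation. He does not study its finiteness, but remarks at the end that its associated variety, unlike that of the affine algebra, should give back a nilpotent orbit. His construction passes through the factorizable Satake equivalence, and its explicit form depends on knowing certain cells. We keep the regular representation and replace the geometry by its trace on the Knizhnik--Zamolodchikov equation, where a Hecke modification becomes a gauge transformation with Laurent polynomial entries. That makes sense at any rational level and needs no cells. It supplies enough modules with trivial monodromy to exclude every non-nilpotent element from the associated variety of the extension.

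Thus, for every simple Lie algebra $\g$ and every $k$ with $k+h^\vee\in\QQ_{>0}$, we obtain
\begin{align*}
L_k(\g)&=U^{Z}, &&U\text{ simple and quasi-lisse},\\
\cW_k(\g)&=A^{Z'}, &&A\text{ simple and $C_2$-cofinite}.
\end{align*}
Here $U$ and $A$ are $\ZZ_{\geqslant0}$-graded vertex operator superalgebras, and $Z,Z'$ are linearly reductive algebraic supergroups. The precise statements are the last two theorems below, and a table at the end compares them with the literature. We do not compute $Z$, and we have not proved that it is always an ordinary group. Whenever it is, the extension can be chosen purely even. Nor do we identify our algebras with those of~\cite{Ye25} or~\cite{FT10} at the levels where these are defined.

\textbf{Conventions.} We work over $\CC$. The invariant form with $(\theta,\theta)=2$, where $\theta$ is the highest root, identifies $\g$ with $\g^*$ and $\h$ with $\h^*$. The adjoint group is $G$. The weight, root and coroot lattices are $P,Q,Q^\vee$, and the fundamental weights are the $\omega_i$. We fix $\kappa=k+h^\vee\in\QQ_{>0}$ and write $V=L_k(\g)=V^k/I$. For dominant $\lambda\in P$, we denote by $E_\lambda$ the simple $\g$-module, by $V^k(\lambda)$ the Weyl module and by $L(\lambda)$ its simple quotient. Their lowest conformal weight is
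\[\Delta_\lambda=(\lambda,\lambda+2\rho)/2\kappa,\]
which is strictly positive for $\lambda\neq0$. The contragredient of $M$ is $M'$. For a vertex superalgebra $U$ we put $R_U=U/C_2(U)$; its reduced spectrum is the associated variety $X_U$. We use Li's decreasing filtration~\cite{Li05}, which satisfies $F^nU=U$ for $n\leqslant0$, $F^1U=C_2(U)$, and
\begin{equation}\label{li}
u_{(j)}F^nU\subset F^{n-j-1}U\qquad(u\in U,\ j,n\in\ZZ).
\end{equation}

\textbf{Acknowledgements.} Besides~\cite{Ye25}, and through it the chiral Hecke algebra of Beilinson and Drinfeld, we borrow from several sources. The rank one gauge transformations are those of the dynamical Weyl group of Tarasov--Varchenko and Etingof--Varchenko~\cite{TV00,EV02}. The first theorem was suggested by the behaviour of Frobenius twists for Lusztig's quantum group. The use of free fields at an irregular singularity follows Fedorov~\cite{Fed10}, and the use of associativity to compare an algebra with its invariants is in the spirit of Miyamoto's work on orbifolds. The semisimplicity and rigidity with which we begin were announced by McRae in~\cite{McR26}. We include a proof and claim no novelty for them.

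\medskip

For a $\gh$-module $M$ of level $k$, graded by generalized eigenvalues of $L_0$ and bounded below, put $M^\flat=M/\gh_-M$, where $\gh_-=t^{-1}\g[t^{-1}]$. Lifts of a basis of $M^\flat$ generate $M$ over $\cU(\gh_-)$. By the Sugawara formula, $L_0$ acts by $\Delta_\lambda$ on any copy of $E_\lambda$ in $M^\flat$. Let $\cC$ be the category of such $V$-modules with $M^\flat$ finite-dimensional. These are the $C_1$-cofinite grading-restricted generalized $V$-modules. By Huang's theorem~\cite{Hua25}, $\cC$ is a braided monoidal category with twist $e^{2\pi iL_0}$. Its product $\boxtimes$ represents intertwining operators, and its associativity constraint re-expands their convergent products as iterates.

We also use Nahm's bound~\cite{Nah94,Miy14}, for $V$ or for $V^k$. If the coefficients of an intertwining operator $M_1\times M_2\to M_3$ span $M_3$, and $M_1^\flat,M_2^\flat$ are finite-dimensional, then
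\begin{equation}\label{nahm}
M_3^\flat\text{ is a quotient of the $\g$-module }M_1^\flat\otimes M_2^\flat.
\end{equation}
Indeed, a vector in the graded dual of $M_3^\flat$ is determined by the form it induces on $M_1\otimes M_2$ at $z=1$. This form is invariant under the $\g$-valued rational functions which have poles only at $0,1$ and vanish at $\infty$. It is therefore determined by its values on $\g$-stable lifts of $M_1^\flat$ and $M_2^\flat$.

Let us check that $\cC$ is rigid and semisimple. The conformal weights of $M\in\cC$ are nonnegative, and its part of weight zero is $M^{\g[t]}=\Hom(V,M)$. Hence $V$ is projective. For simple $M=L(\lambda)$ in $\cC$, the canonical surjection $M'\boxtimes M\to V$ therefore splits. By~\eqref{nahm}, $M^{\boxtimes n}$ is generated over $\cU(\gh_-)$ by at most $(\dim E_\lambda)^n$ vectors, whose weights lie between $0$ and $\Delta_{n\lambda}=O(n^2)$. The part of $\cU(\gh_-)$ of degree at most $D$ has dimension $e^{O(\sqrt D)}$. So $\dim\End(M^{\boxtimes n})=e^{O(n)}$.

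Now we apply the theorem of Etingof and Penneys~\cite[Theorem 1.1]{EP24}. Take a $\CC$-linear Karoubian braided category with finite-dimensional Hom spaces and $\End(\vac)=\CC$. An object $M$ with $\End(M)=\CC$ is then rigid as soon as $\vac$ is a summand of some $M'\otimes M$ and $\dim\End(M^{\otimes n})<n!$ for some $n$. So every simple $M\in\cC$ is rigid. Its dual is $M'$, since both represent $\Hom(-\boxtimes M,V)$. The functor $\Hom(M,-)=\Hom(V,-\boxtimes M')$ preserves surjections, so $M$ is projective. Any nonzero object of $\cC$ is finitely generated and has a simple quotient, which splits off. Induction on the dimension of $(-)^\flat$ gives semisimplicity.

Write $S$ for the set of dominant $\lambda\in P$ with $L(\lambda)\in\cC$. For dominant $\lambda,\mu\in P$ we claim that
\begin{equation}\label{cartan}
\lambda+\mu\in S\ \Longrightarrow\ \lambda,\mu\in S\text{ and }L(\lambda+\mu)\subset L(\lambda)\boxtimes L(\mu).
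\end{equation}
By~\cite{FZ92,Li99}, intertwining operators from two Weyl modules to the contragredient of a third correspond to $\g$-maps between their top spaces. Take the operator given by the projection $E_\lambda\otimes E_\mu\to E_{\lambda+\mu}$. By~\eqref{nahm}, its image is generated in weights at most $\Delta_{\lambda+\mu}$, hence by the top space. So the image is the socle $L(\lambda+\mu)$. If $I$ acts by zero on it, weak commutativity and skew-symmetry show that the operator factors through $V^k(\lambda)/I\cdot V^k(\lambda)$ and $V^k(\mu)/I\cdot V^k(\mu)$. These are then nonzero indecomposable objects of $\cC$, hence simple. This proves~\eqref{cartan}.

An object of $\cC$ is \emph{transparent} if its double braiding with every object is the identity. The following statement takes the place of the factorization structure in~\cite{Ye25}.

\begin{thm*}[transparency]
If $\lambda\in S$ and $\lambda=\kappa\nu$ with $\nu\in Q^\vee$, then $L(\lambda)$ is transparent.
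\end{thm*}

To prove it, put $M=L(\lambda)$ and fix a simple object $Y=L(\mu)$ and a simple summand $X=L(\pi)$ of $Y\boxtimes M$. Write $\Delta=\Delta_\mu$. By the balancing identity for the twist, we must show that $\delta=\Delta_\pi-\Delta_\lambda-\Delta$ is an integer.

The projection $Y\boxtimes M\to X$ is adjoint to a nonzero map $M\to Y'\boxtimes X$, which has a retraction $Y'\boxtimes X\to M$. Let $\cY$ and $\cY'$ be the intertwining operators of the projection and of the retraction. By construction, the composite $Y'\boxtimes Y\boxtimes M\to M$ is nonzero on $V\boxtimes M$, where $V$ is the unique trivial summand of $Y'\boxtimes Y$. Let $v\in M$ be the highest weight vector and $v^*\in M'$ the dual weight vector. Define a linear form on $E=E_\mu\otimes E_\mu^*$ by
\[\Phi(z)(y\otimes y')=\langle v^*,\cY'(y',1)\,\cY(y,z)\,v\rangle,\qquad 0<z<1.\]
It is $z^\delta$ times a convergent power series in $z$, and it factors through the zero weight space $E^0$. All the other summands of $Y'\boxtimes Y$ have strictly positive conformal weights. Associativity therefore gives
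\begin{equation}\label{limit}
\lim_{z\to1}\,(1-z)^{2\Delta}\,\Phi(z)(y\otimes y')=c\,\langle y',y\rangle,\qquad c\neq0.
\end{equation}

Choose root vectors with $(e_\alpha,e_{-\alpha})=1$. Write the Casimir tensor as $\Omega=\Omega_0+\Omega_++\Omega_-$, where $\Omega_\pm=\sum_{\alpha>0}e_{\pm\alpha}\otimes e_{\mp\alpha}$. Superscripts will indicate the factor of $E$ on which an operator acts. Insert the Sugawara formula for $L_{-1}y$ in $\Phi$, and move each mode to the side where it kills $v$ or $v^*$. One gets the Knizhnik--Zamolodchikov equation
\[\kappa z\partial_z\Phi=\Phi\circ\Bigl(\frac{z\,\Omega}{z-1}+\lambda^{(1)}-\Omega_+-\sum_{\alpha>0}(e_{-\alpha}e_\alpha)^{(1)}\Bigr).\]
On $E^0$ the last sum equals $\kappa\Delta+\frac12\Omega_0-\rho^{(1)}$. For $\xi\in\h$ set
\[\nabla_\xi=\kappa z\partial_z+\xi^{(1)}+r(z),\qquad r(z)=\frac{z\,\Omega}{z-1}-\frac{\Omega_0}2-\Omega_+=\frac{z+1}{2(z-1)}\,\Omega-\frac{\Omega_+-\Omega_-}2 .\]
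For any $E^0$-valued function $\Psi$, the equation then reads
\begin{equation}\label{pair}
\kappa z\partial_z\bigl(z^\Delta\Phi(\Psi)\bigr)=z^\Delta\Phi(\nabla_{\lambda+\rho}\Psi).
\end{equation}
Let $\iota\in E^0$ be the canonical invariant tensor. Call $\xi$ \emph{good} if $\nabla_\xi$ annihilates a function of the form
\begin{equation}\label{good}
\Psi(z)=z^{-\Delta}(1-z)^{2\Delta}\,p(z),\qquad p\in E^0[z,z^{-1}],\quad p(1)=\iota.
\end{equation}
Since $\Omega\iota=-2\kappa\Delta\iota$ and $(\Omega_+-\Omega_-)\iota=-2\rho^{(1)}\iota$, the point $-\rho$ is good, with $p=\iota$.

We move this solution by the affine Weyl group $W\ltimes\kappa Q^\vee$. Regard the real affine roots as the functions $\xi\mapsto(\alpha,\xi)+n\kappa$ on $\h$. The simple ones are $a_i(\xi)=(\alpha_i,\xi)+\kappa\delta_{i0}$, where $\alpha_0=-\theta$. Fix $i$, and put $d=(\alpha_i,\alpha_i)/2$ and $\zeta=a_i(\xi)/d$, so that $s_i\xi=\xi-\zeta\alpha_i$. We claim that
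\begin{equation}\label{step}
\xi\text{ good and }a_i(\xi)>0\ \Longrightarrow\ s_i\xi\text{ good}.
\end{equation}
Let $\g[t,t^{-1}]$ act on $E$-valued functions, by evaluation at $t=z$ on the first factor and at $t=1$ on the second. Let $e,h,f$ be its $i$-th Chevalley triple. For $|z|<1$ we have $-r=\frac12\Omega_0+\Omega_++\sum_{n\geqslant1}z^n\Omega$. This is $\frac12\Omega_0$ plus the canonical tensor summed over all positive affine roots. The sum over the positive roots other than the $i$-th simple one commutes with $e$ and $f$, because their root spaces form a sum of finite-dimensional modules for the triple. So does $\Omega_0+d\,(e^{(1)}f^{(2)}+f^{(1)}e^{(2)})$, and so does $\kappa z\partial_z+\xi^{(1)}-\frac12d\zeta h^{(1)}$. Hence
\[\nabla_\xi=D+\tfrac d2\bigl(\zeta h^{(1)}+f^{(1)}e^{(2)}-e^{(1)}f^{(2)}\bigr),\]
where $D$ commutes with the triple and is the same for $\xi$ and $s_i\xi$.

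Let $\mathsf C=\frac12(ef+fe)+\frac14h^2$, which acts by $m(m+1)$ on the component of spin $m$. Then $f^{(1)}e^{(2)}-e^{(1)}f^{(2)}=\frac12[\mathsf C,h^{(1)}]$. The operator $h^{(1)}$ changes the spin by at most one. It anticommutes with the Weyl element of the triple, which acts on $E^0$ by $(-1)^m$. So on $E^0$ we have $h^{(1)}=h_++h_-$, where $h_\pm$ changes the spin by $\pm1$. On the component of spin $m$ this gives
\begin{equation}\label{spin}
\nabla_\xi=D+\tfrac d2\bigl((\zeta+m+1)\,h_++(\zeta-m)\,h_-\bigr).
\end{equation}
For $\zeta>0$, let $B$ act on that component by $\prod_{j=1}^m\frac{j-\zeta}{j+\zeta}$. Formula~\eqref{spin} shows that $B\nabla_\xi=\nabla_{s_i\xi}B$. As $B$ is a polynomial in $\mathsf C$, its entries are Laurent polynomials in $z$. At $z=1$ the vector $\iota$ has spin zero, so $B$ fixes it. This proves~\eqref{step}.

Let $\fl$ be the centralizer of the dominant coweight $\nu$, and let $w_\fl$ and $w_0$ be the longest elements of the Weyl groups of $\fl$ and $\g$. Consider $w:\xi\mapsto w_\fl w_0\xi+\kappa\nu$. If $\mathfrak A$ is the fundamental alcove, every positive root is negative on $w_\fl\mathfrak A-\kappa\nu$. Hence $w^{-1}\mathfrak A=w_0(w_\fl\mathfrak A-\kappa\nu)$ lies in the dominant chamber. The affine roots which are positive on $\mathfrak A$ and negative on $w^{-1}\mathfrak A$ are therefore of the form $n\kappa-(\alpha,\cdot)$, with $\alpha>0$ and $n\geqslant1$. They are all strictly positive at $-\rho$. Their values there are the numbers $a_i(\xi)$ met when a reduced word for $w$ is applied to $-\rho$ letter by letter. By~\eqref{step}, the point $\xi=w(-\rho)=\lambda+w_\fl\rho$ is good. Let $\Psi$ be its solution~\eqref{good}.

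We have reached $\lambda+w_\fl\rho$ and not $\lambda+\rho$, but the difference does no harm. For each simple root of $\fl$ we have $\zeta=-1$ at $\xi$. By~\eqref{spin}, $\nabla_\xi$ then preserves the functions with values in the invariants $E^\fl$. The quotient system on $E^0/E^\fl$ has a simple pole at $z=1$. Its exponents there are eigenvalues of $-\Omega/\kappa$, which have the form $2\Delta-\Delta_{\mu'}\leqslant2\Delta$. The image of $\Psi$ is $(1-z)^{2\Delta+1}$ times a holomorphic function, so it is zero. Thus $\Psi$ is $\fl$-invariant.

The form $\Phi$ is $\fl$-invariant too, because $v$ and $v^*$ span dual characters of $\fl$. The linear form $a\mapsto\Phi(a^{(1)}\Psi)$ on $\fl$ is then invariant, and so vanishes on $\rho-w_\fl\rho\in[\fl,\fl]$. Consequently $\Phi(\nabla_{\lambda+\rho}\Psi)=0$. By~\eqref{pair}, the function $(1-z)^{2\Delta}\Phi(z)(p(z))$ is constant, and by~\eqref{limit} its value is $c\dim E_\mu\neq0$. Since it belongs to $z^\delta\CC((z))$, the number $\delta$ is an integer. The theorem is proved.

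We can now build the extension. Choose an integer $N\geqslant1$ such that $NP\subset Q\cap\kappa Q^\vee$ and $\Delta_\lambda\in\ZZ$ for all $\lambda\in NP$. Let $\cT\subset\cC$ consist of the sums of transparent $L(\lambda)$ with $\lambda\in Q$ and $\Delta_\lambda\in\ZZ$. It is a semisimple rigid symmetric subcategory with trivial twist. By the theorem, it contains $L(\lambda)$ for all $\lambda\in S\cap NP$.

Write any $\lambda\in S$ as $\lambda_0+\sum_in_iN\omega_i$, where the coordinates of $\lambda_0$ lie in $[0,N)$. By~\eqref{cartan},
\begin{equation}\label{division}
L(\lambda)\subset L(\lambda_0)\boxtimes L(N\omega_1)^{\boxtimes n_1}\boxtimes L(N\omega_2)^{\boxtimes n_2}\boxtimes\cdots,
\end{equation}
and every $L(N\omega_i)$ with $n_i>0$ lies in $\cT$. If $L(\lambda)\in\cT$, then $L(\lambda_0)\in\cT$ by duality. So $\cT$ is finitely generated. By~\eqref{nahm}, lengths of tensor powers in $\cT$ grow at most exponentially. Deligne's theorem~\cite{Del02} says that such a symmetric tensor category is the category of representations of an affine algebraic supergroup $Z$ on which a certain element of order at most two acts by parity. Since $\cT$ is semisimple, $Z$ is linearly reductive.

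Let $V_\chi\in\cT$ correspond to the irreducible representation $\chi$. The regular representation gives a commutative superalgebra with trivial twist,
\[U=\bigoplus_\chi\chi^*\otimes V_\chi,\]
in the direct limit completion of $\cC$. Such algebras are the same as $\ZZ$-graded conformal vertex superalgebra extensions of $V$ in that completion~\cite{HKL15,CKL20,CMY22}. We call $U$ the \emph{hull} of $V$. The supergroup $Z$ acts on it through the factors $\chi^*$, and $U^Z=V$. It is simple, since $\mathcal O(Z)$ has no proper nonzero translation-invariant ideal. Only finitely many $\Delta_\lambda$ lie below a given bound, so the weight spaces of $U$ are finite-dimensional, with $U_0=\CC\vac$. Finally, its isotypic components multiply as matrix coefficients do:
\begin{equation}\label{mult}
\chi_3\subset\chi_1\otimes\chi_2\ \Longrightarrow\ \chi_3^*\otimes V_{\chi_3}\subset\sum_{j\in\ZZ}(\chi_1^*\otimes V_{\chi_1})_{(j)}(\chi_2^*\otimes V_{\chi_2}).
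\end{equation}
If $Z$ is an ordinary group, each $V_\chi$ has a parity. One may then replace $\cT$ by its even part and $N$ by $2N$, using~\eqref{cartan}. Nothing below changes, and $U$ becomes purely even.

\begin{thm*}[affine algebras]
Let $\g$ be simple and $k+h^\vee\in\QQ_{>0}$. The hull $U$ is a simple vertex operator superalgebra with $U^Z=L_k(\g)$. The algebra $R_U$ is a finite module over $\CC[\g]$, supported in the nilpotent cone. In particular, $U$ is finitely strongly generated and quasi-lisse.
\end{thm*}

The last sentence follows from the one before it. Indeed, $X_U$ is then finite and $G$-equivariant over the nilpotent cone, so it has finitely many $G$-orbits. The action is Hamiltonian, so each orbit lies in a symplectic leaf.

Finiteness comes from comparing a linear quantity with a quadratic one. Let $U^{\mathrm{gen}}$ be the sum of the isotypic components of $U$ for the finitely many $L(\lambda_0)$ and $L(N\omega_i)$ which lie in $\cT$. Let $\Sigma$ be the sum of their top spaces, and $\Delta_{\max}$ the largest conformal weight in $\Sigma$. Let $\Sigma_n$ be the span of the vectors $b^1_{(j_1)}\cdots b^n_{(j_n)}\vac$ with $b^i\in\Sigma$ and $j_i\in\ZZ$. By~\eqref{li}, a homogeneous vector of $\Sigma_n$ of weight greater than $n\Delta_{\max}$ lies in $C_2(U)$.

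For $a\in\g$ and $b\in\Sigma$ we have $[a_{(m)},b_{(j)}]=(a_{(0)}b)_{(m+j)}$. Hence $M_n=\cU(\gh_-)\Sigma_n$ is a $V$-submodule of $U$, and $b_{(j)}M_{n-1}\subset M_n$. The vectors $u$ with $u_{(j)}M_{n-1}\subset M_n$ for all $j$ form a $V$-submodule. It contains $\Sigma$, and therefore $U^{\mathrm{gen}}$. By~\eqref{division} and~\eqref{mult}, the $L(\lambda)$-isotypic component of $U$ thus lies in $M_n$, for some $n$ bounded linearly in $\lambda$. Its image in $R_U/\g R_U$ is concentrated in weights at most $n\Delta_{\max}$, while its own weights are at least $\Delta_\lambda$. Since $\Delta_\lambda$ grows quadratically, this image vanishes for all but finitely many $\lambda$. For the remaining $\lambda$ it is spanned by the top space. So $R_U/\g R_U$ is finite-dimensional, and $R_U$ is finite over $\CC[\g]$ by the graded Nakayama lemma.

The support of $R_U$ is closed and $G$-stable. Suppose it is not contained in the nilpotent cone. Then it contains a nonzero $x\in\h$ whose centralizer is a standard Levi subalgebra. We now denote this subalgebra by $\fl$, and write $\g=\n_-\oplus\fl\oplus\n$. Let $\ev_x$ be the composite of $V^k\to R_{V^k}=\CC[\g]$ with evaluation at $x$. Our assumption implies that
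\begin{equation}\label{evx}
\ev_x\text{ factors through }V\text{ and vanishes on }V\cap C_2(U).
\end{equation}
We shall use the first half of~\eqref{evx} to produce an object of $\cT$, and then show that this object contradicts the second half.

Recall the parabolic Wakimoto realization~\cite[\S6.3]{Fre07}. Let $\cB$ be the tensor product of the $\beta\gamma$-system on the group $G_\n=\exp\n$ with the simple affine vertex algebra of $\fl$ at the level $\kappa(\cdot,\cdot)-\frac12\mathrm{Killing}_\fl$. It is a simple vertex algebra. There is a homomorphism $\varphi:V^k\to\cB$ which lifts the action of $\g$ on the open cell of the partial flag variety. For $a\in\g$ it has the form
\[\varphi(a)=\sum_\alpha{:}P_a^\alpha(\gamma)\beta_\alpha{:}+\sum_\alpha Q_a^\alpha(\gamma)\,\partial\gamma_\alpha+\sum_jR_a^j(\gamma)\,b_j .\]
Here $(b_j)$ is a basis of $\fl$, and $\sum P_a^\alpha\partial_\alpha$ is the vector field of $a$ on $G_\n$. The element $\sum R_a^j(g)b_j$ is the $\fl$-component of $\Ad(g^{-1})a$. We grade $\cB$ by $\h$-weight and by degree, with $\gamma$ in degree $0$ and $\beta,b$ in degree $1$. The bigraded pieces are finite-dimensional, and we write $\cB^\vee$ for the bigraded dual.

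For a character $\lambda$ of $\fl$, replace the Heisenberg factor of $\cB$ by its Fock module. This gives a $\cB$-module $\cB_\lambda$ with a highest weight vector $|\lambda\rangle$, whose coefficient we denote by $\langle\lambda|$. Viewing $x$ as a central current of $\fl$, put $\tau=\exp(x_{(1)}/\kappa)$. It is the automorphism of $\cB$ which sends $b\in\fl$ to $b+(x,b)\vac$ and fixes $\beta$ and $\gamma$. It acts compatibly on $\cB_\lambda$ and fixes $|\lambda\rangle$. We have
\begin{equation}\label{twist}
\tau\varphi(a)=\varphi(a)+q_a(\gamma),\qquad q_a(g)=(\Ad(g)x,a).
\end{equation}
The form $\langle0|\tau\varphi$ on $V^k$ comes from a character of $R_{V^k}$ which sends $a$ to $(x,a)$. So it equals $\ev_x$. We claim that
\begin{equation}\label{cyclic}
\begin{gathered}
\text{for each }\psi\in\cB^\vee\text{ there is }\Theta\in\cU(\gh)\text{ such that}\\
\psi(\tau\varphi(u))=\ev_x(\Theta u)\quad\text{for all }u\in V^k.
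\end{gathered}
\end{equation}

Let $\gh$ act on $\cB$ through $\tau\varphi$, and let $\mathcal D=\langle0|\circ\cU(\gh)\subset\cB^\vee$. It suffices to show that $\mathcal D=\cB^\vee$. Let $\gr\mathcal D$ be the span of the components of highest degree of the elements of $\mathcal D$. It is bigraded. For $a\in\fl\oplus\n$ the function $q_a$ is constant, so $\gr\mathcal D$ is stable under the modes of $\varphi(a)$. For $a\in\n_-$, composition with $\varphi(a)_{(m)}$ raises the degree of a form by $m$, whereas composition with $q_a(\gamma)_{(m)}$ raises it by $m+1$. So $\gr\mathcal D$ is stable under the modes of $q_a(\gamma)$.

These fields generate $\cB$. First, $g\mapsto\Ad(g)x-x$ is an isomorphism from $G_\n$ to $\n$, so the $q_a$ generate $\CC[G_\n]$ and give all the $\gamma_\alpha$. Next, the vector fields of $\n$ form a frame on $G_\n$, so the $\varphi(a)$ with $a\in\n$ give all the $\beta_\alpha$. Finally, the $\varphi(a)$ with $a\in\fl$ give the $b_j$. The annihilator of $\gr\mathcal D$ is therefore an ideal of $\cB$. It does not contain $\vac$, so it is zero. Thus $\gr\mathcal D=\cB^\vee$, and induction on the degree gives $\mathcal D=\cB^\vee$. This proves~\eqref{cyclic}.

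Since $\ev_x$ vanishes on the $\gh$-submodule $I$, it follows from~\eqref{cyclic} that $\varphi(I)=0$. So every $\cB_\lambda$ is a $V$-module. The fundamental weights which are characters of $\fl$ span its centre. We can therefore choose one of them, $\omega_i$, with $(\omega_i,x)\neq0$. Put $\lambda=N\omega_i$. The part of $\cB_\lambda$ of degree zero consists of the sections over the open cell of the line bundle attached to $\lambda$. By Borel--Weil, $v=|\lambda\rangle$ generates $E_\lambda$ there. The $V$-submodule $M$ generated by $v$ is then an indecomposable object of $\cC$. So $M=L(\lambda)$, and $M=V_\chi$ for some $\chi$ by the transparency theorem.

Let $\eta$ be the restriction of $\langle\lambda|\tau$ to $M$. By~\eqref{twist}, we have $\eta(a_{(-1-j)}m)=\delta_{j0}(x,a)\,\eta(m)$ for $a\in\g$, $j\geqslant0$ and $m\in M$. The Sugawara formula then gives $\kappa\,\eta(L_{-1}m)=\eta(x\cdot m)$, where $x$ now acts as an element of $\g$. Therefore
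\begin{equation}\label{nonzero}
\eta(L_{-1}^nv)=\bigl((\lambda,x)/\kappa\bigr)^n\neq0\qquad\text{for all }n\geqslant0.
\end{equation}

We compute the same number inside $U$. Take a homogeneous basis $(\epsilon_i)$ of $\chi^*$ and a basis $(\epsilon^i)$ of $\chi$ such that $\sum_i\epsilon_i\otimes\epsilon^i$ is invariant. Put $v_i=\epsilon_i\otimes v$ and $v^i=\epsilon^i\otimes v^*$, where $v^*\in M'$ is dual to $v$. The series
\[u(s)=\sum_iY(v_i,s)v^i=\sum_nu_ns^n\]
is $Z$-invariant, so $u_n\in V\cap F^nU$ by~\eqref{li}.

The component in $V$ of the product $(\chi\otimes M')\times(\chi^*\otimes M)\to U$ is $Z$-invariant. It is thus a multiple of the pairing of $\chi$ with $\chi^*$, tensored with the canonical intertwining operator $M'\times M\to V$. The multiple is nonzero by~\eqref{mult}. As $U$ is nonnegatively graded with $U_0=\CC\vac$, we get
\[Y(v^i,z)v_1=z^{-2\Delta_\lambda}\bigl(c'\,\delta_{i1}\vac+O(z)\bigr),\qquad c'\neq0.\]
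For a sufficiently large integer $K$, weak associativity gives
\[(s+z)^K\,Y(u(s),z)\,v_1=(s+z)^K\sum_iY(v_i,s+z)\,Y(v^i,z)\,v_1,\]
where powers of $s+z$ are expanded in nonnegative powers of $z$. The coefficient of $z^{-2\Delta_\lambda}$ on the right is $c's^Ke^{sL_{-1}}v_1$. Take in it the coefficient of $s^{K+n}$, and identify $\epsilon_1\otimes M$ with $M$. We find
\begin{equation}\label{identity}
\frac{c'}{n!}\,L_{-1}^nv=\sum_{j=0}^K\binom Kj\,(u_{n+j})_{(2\Delta_\lambda+j-1)}\,v .
\end{equation}

The mode indices on the right do not depend on $n$. For each $j$, the form
\[\psi_j(b)=\langle\lambda|\,b_{(2\Delta_\lambda+j-1)}\,|\lambda\rangle\]
on $\cB$ is bihomogeneous, so it lies in $\cB^\vee$. Let $\Theta_j$ be given by~\eqref{cyclic}. Then
\[\eta\bigl((u_{n+j})_{(2\Delta_\lambda+j-1)}v\bigr)=\psi_j(\tau\varphi(u_{n+j}))=\ev_x(\Theta_ju_{n+j}).\]
By~\eqref{li}, each $\Theta_j$ lowers Li's filtration by a bounded amount. For large $n$ the vector $\Theta_ju_{n+j}$ thus lies in $V\cap C_2(U)$, where $\ev_x$ vanishes by~\eqref{evx}. So $\eta$ kills the right side of~\eqref{identity}, which contradicts~\eqref{nonzero}. The support of $R_U$ is therefore nilpotent, and the theorem is proved.

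We turn to $\cW$-algebras. Let $H$ be the principal Drinfeld--Sokolov reduction in degree zero. Thus $H(V^k)=\cW^k(\g)$, and its simple quotient is $\cW_k(\g)$. We use four known facts.
\begin{enumerate}
\item[(a)] The functor $H$ commutes with direct limits, and is exact on graded $G[[t]]$-integrable modules of level $k$~\cite{Ara15}.
\item[(b)] The module $H(V^k(\lambda))$ has finite-dimensional weight spaces, with weights in $\Delta_\lambda-(\lambda,\rho^\vee)+\ZZ_{\geqslant0}$~\cite{AF19}.
\item[(c)] Let $U$ be a $\ZZ_{\geqslant0}$-graded conformal extension of a quotient of $V^k$, with finite-dimensional weight spaces. Then $R_{H(U)}\cong R_U\otimes_{\CC[\g]}\CC[\mathcal S]$, where $\mathcal S$ is the Kostant slice~\cite{Ara15,Ara18}. The parity of $U$ plays no role here, the currents being even.
\item[(d)] One has $\cW^k(\g)\cong\cW^{\check k}({}^L\g)$ whenever the shifted levels satisfy $r^\vee\kappa\check\kappa=1$, where $r^\vee$ is the lacing number. This is Feigin--Frenkel duality; see~\cite{AFO18} for arbitrary levels.
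\end{enumerate}

\begin{thm*}[$\cW$-algebras]
Let $\g$ be simple and $k+h^\vee\in\QQ_{>0}$. There is a simple $C_2$-cofinite vertex operator superalgebra $A=\bigoplus_{n\in\ZZ_{\geqslant0}}A_n$ with $A_0=\CC\vac$, and an action on $A$ of a linearly reductive algebraic supergroup $Z'$, fixing the conformal vector, such that $A^{Z'}=\cW_k(\g)$.
\end{thm*}

The only difficulty is that $H(U)$ may be zero. Duality allows us to avoid it. Put
\[m(\g)=\min_i\frac{(\omega_i,\omega_i+2\rho)}{2(\omega_i,\rho^\vee)}.\]
Its values are as follows.
\[\renewcommand{\arraystretch}{1.5}
\begin{array}{c|ccccc}
\g&\mathrm A,\mathrm D,\mathrm E&\mathrm B_n&\mathrm C_n&\mathrm F_4&\mathrm G_2\\\hline
m(\g)&>1&\frac{2n+1}{2n+2}&\frac{2n+1}{4n-2}&\frac34&\frac23
\end{array}\]
In every case $r^\vee m(\g)\,m({}^L\g)>1$. So either $\kappa<m(\g)$ or $\check\kappa<m({}^L\g)$, and by (d) we may assume the former. Dominant weights have nonnegative scalar products, so this gives $\Delta_\lambda>(\lambda,\rho^\vee)$ for every nonzero dominant $\lambda\in P$.

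Filter $I$ by the submodules generated in conformal weight at most $n$. The successive quotients are quotients of sums of Weyl modules $V^k(\lambda)$ with $\lambda\neq0$. By (a) and (b), the weights of $H(I)$ are strictly positive. Hence $H(V)$ is a nonzero quotient of $\cW^k(\g)$. Likewise, the weights of $H(V_\chi)$ are strictly positive integers when $\chi$ is nontrivial, and the lowest of them tends to infinity with $\chi$. Thus
\[H(U)=\bigoplus_\chi\chi^*\otimes H(V_\chi)\]
is $\ZZ_{\geqslant0}$-graded, with finite-dimensional weight spaces and with $H(U)_0=\CC\vac$. The Kostant slice meets the nilpotent cone in a single point. By (c) and the preceding theorem, $H(U)$ is $C_2$-cofinite.

The ideal generated by a vector $u$ is the span of the $a_{(j)}u$. So $H(U)$ has a unique maximal ideal $\mathfrak m$, consisting of those $u$ for which every $a_{(j)}u$ has zero vacuum coefficient. This description shows that $\mathfrak m$ is $Z$-stable. When $u$ lies in $H(V)=H(U)^Z$, the vacuum coefficient of $a_{(j)}u$ depends only on the invariant component of $a$. Hence $\mathfrak m\cap H(V)$ is the maximal ideal of $H(V)$. The quotient $A=H(U)/\mathfrak m$ is simple and $C_2$-cofinite, and by complete reducibility its invariants are $\cW_k(\g)$. This proves the theorem, with $Z'$ the supergroup attached either to $(\g,k)$ or to $({}^L\g,\check k)$.

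It remains to place these results among the earlier ones. Table~\ref{lit} lists the closest that we know.

\begin{table}[htb]
\caption{Earlier results}\label{lit}
\centering\footnotesize
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{llll}
algebra & level & extension & finiteness\\\hline
$L_k(\g)$ & admissible & none needed & quasi-lisse \cite{Ara15}\\
$L_k(\g)$ & some other levels & none needed & quasi-lisse \cite{ADS26}\\
$\cW_k(\fsl_2)$ & $\kappa=p$ & triplet algebra & $C_2$-cofinite \cite{AM08}\\
$L_k(\fsl_2)$ & $\kappa=1/p$ & $\mathrm{FT}_p(\fsl_2)$ & quasi-lisse \cite{CNS23}\\
$\cW^k(\g)$, type ADE & $\kappa=p$ & $W(p)_Q$ \cite{FT10,Sug21,Sug23} & left as a conjecture\\
$L_k(\fsl_n)$ & $k=-1$ & simple currents \cite{AM21} & left as a conjecture\\
$L_k(\fsl_n)$ & $k=-1$ & hypertoric superalgebra & quasi-lisse \cite{AFM26}\\
$L_k(\g)$ & some integers & $\mathcal V_\sigma$ \cite{Ye25} & not studied\\\hline
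\end{tabular}
\end{table}

The extensions in this table all live at levels where $\kappa$ or $1/\kappa$ is an integer. At $\kappa=p/q$ with $p,q\geqslant2$, the logarithmic models $\cW_{p,q}$ of~\cite{FGST06} answer a different question: they extend the universal Virasoro algebra and are not simple. The conjectures of Shan, Yan and Zhao~\cite{SYZ25,SYZ26} describe the associated variety of $L_k(\g)$ itself in terms of sheets, and predict that it often leaves the nilpotent cone. Our argument does not need to know this variety.

As for fusion, the inclusions of representation categories found in~\cite{Ye25} at particular integer levels now have a counterpart at every rational level above the critical one. By~\eqref{division}, this counterpart has finite index. There are finitely many ordinary $L_k(\g)$-modules such that every simple ordinary module occurs in the fusion product of one of them with some $V_\chi$.

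\end{document}
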